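\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[a4paper,left=3cm,right=3cm]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}
\setlist[enumerate,1]{label={(\arabic*)}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Rank}{rank}
\DeclareMathOperator{\ann}{ann}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ad}{ad}
\newcommand{\M}{\operatorname{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sub}{\subseteq}
\newcommand{\Alg}{\mathcal{A}}
\newcommand{\Cen}{\mathcal{Z}}
\newcommand{\U}{\mathcal{U}}
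\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\tor}{\mathrm{tor}}
\newcommand{\inv}{\mathrm{inv}}

\begin{document}

\title{Rank-Stability Ends in Dimension Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a finite-dimensional Lie algebra over an arbitrary field is rank-stable if and only if its dimension is at most two. In particular, two matrices that almost commute in the normalized rank distance are close to commuting matrices, whereas three such matrices need not be. This settles the rank-stability problem for $\Z^d$. The same threshold holds for the Krull dimension of a normal affine domain and, in characteristic zero, for the Hirsch length of a virtually polycyclic group.
\end{abstract}

\maketitle

\section{Introduction}

A system of equations is stable, in the sense of Ulam \cite{Ulam}, if whatever nearly solves it lies near a true solution. The most studied system is commutativity, for which the answer depends on the metric and on the number of unknowns. In the operator norm, Lin \cite{Lin} proved stability for two self-adjoint matrices, and Davidson \cite{Davidson} disproved it for three. In the Hamming distance, Arzhantseva and P\u{a}unescu \cite{AP} proved stability for any number of permutations. Becker, Lubotzky and Thom \cite{BLT} extended this to virtually polycyclic groups, while Ioana \cite{Ioana} used expansion to show that permutation stability is not preserved by direct products.

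For the rank distance, Elek and Grabowski \cite{EG} proved that almost commuting complex matrices are close to commuting ones, provided that each is unitary or self-adjoint. They asked for a counterexample among arbitrary invertible matrices \cite[Remark~2]{EG}. Bauer, Blachar and Greenfeld \cite{BBG} developed rank-stability for associative and Lie algebras. They proved that finite-dimensional associative algebras are rank-stable, and that a finite-dimensional complex Lie algebra is not rank-stable if it is non-solvable or has a non-abelian nilpotent quotient \cite[Theorems~5.1 and~8.5]{BBG}. The other solvable Lie algebras of dimension at least two were left undecided, including the abelian ones. More recently, Bachner studied a uniform variant of rank-stability \cite{Bachner1} and proved that linear sofic representations of an amenable domain are conjugate \cite{Bachner2}.

\subsection{Rank-stability}
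Let $F$ be a field. For $A\in\M_n(F)$ put $\rk A=\frac1n\Rank A$, and let $\widehat A$ be the infinite matrix obtained by padding $A$ with zeros.

\begin{definition}[\cite{BBG}]\label{def:stable}
A finitely presented algebra $\Alg=F\langle x_1,\dots,x_d\rangle/\langle P_j\rangle$ is \textbf{rank-stable} if for each $\eps>0$ there is $\delta>0$ with the following property. Whenever $A_1,\dots,A_d\in\M_n(F)$ satisfy $\rk P_j(\vec A)<\delta$ for all $j$, there are $n'$ and $B_1,\dots,B_d\in\M_{n'}(F)$ such that $P_j(\vec B)=0$ for all $j$ and $\Rank(\widehat{A_i}-\widehat{B_i})<\eps n$ for all $i$.
\end{definition}

This does not depend on the presentation \cite[Theorem~4.1]{BBG}. The analogous property of a Lie algebra $\g$, or of a finitely presented group $G$, is equivalent to the rank-stability of $U(\g)$, or of $F[G]$ \cite[Section~1.1 and Theorem~6.3]{BBG}. No spectral condition is placed on the matrices, so the notion for groups differs from the unitary one of \cite{EG}.

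\subsection{Results and structure of the paper}
We obtain the following classifications.
\begin{itemize}
\item Over any field, a finite-dimensional Lie algebra $\g$ is rank-stable if and only if $\dim\g\le2$ (Theorem~\ref{thm:Lie}).
\item Over any field, a finitely generated commutative normal domain is rank-stable if and only if its Krull dimension is at most $2$ (Theorem~\ref{thm:comm}). Thus almost commuting $d$-tuples of matrices are always close to commuting ones if and only if $d\le2$ (Corollary~\ref{cor:matrices}).
\item Over a field of characteristic zero, a virtually polycyclic group is rank-stable if and only if its Hirsch length is at most $2$ (Theorem~\ref{thm:poly}).
\end{itemize}
The second result gives the counterexample requested in \cite{EG}. It also shows that rank-stability is not preserved by direct products of residually finite groups or by tensor products of residually finite-dimensional algebras, as asked in \cite[Section~7]{BBG}.

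Section~\ref{sec:modules} restates the problem in an ultraproduct, in the spirit of Elek \cite{Elek}. Section~\ref{sec:tiling} starts from Bachner's linear tiling \cite{Bachner2} and extends it to accommodate a nilpotent radical. In Section~\ref{sec:stability} we prove stability by splitting an approximate representation along prime ideals. This parallels the description of Sylvester rank functions by Jaikin-Zapirain and L\'opez-\'Alvarez \cite{JL}. In Section~\ref{sec:instability} we construct a dimension expander that almost commutes with an operator having only small eigenspaces, and turn it into an instability criterion. That expansion can obstruct the stability of a product is Ioana's idea \cite{Ioana}, and a link between wild representation type and non-amenability was suggested in \cite{Elek}. Section~\ref{sec:classification} deduces the classifications.

\smallskip
\noindent\textit{Notation and terminology.}
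Algebras are associative and unital, modules are left modules, and Noetherian means Noetherian on both sides. The letter $\Alg$ denotes a finitely presented $F$-algebra with generators $x_1,\dots,x_d$. Standard facts on Ore extensions and crossed products are in \cite{MR}.

\section{Asymptotic Modules}\label{sec:modules}

Fix a non-principal ultrafilter $\U$ on $\mathbb N$ and integers $n_k\to\infty$. Limits, the symbol $o(\cdot)$ and the phrase ``most $k$'' refer to $\U$. Let $K=F^{\mathbb N}/\U$ be the ultrapower of $F$, and put $\Alg_K=K\otimes_F\Alg$. The extension $K/F$ is separable, by \L o\'s's theorem and Mac Lane's criterion.

A \textbf{space} is a sequence $X=(X_k)$ of finite-dimensional $F$-vector spaces with $\dim_FX_k=O(n_k)$. A morphism $u\colon X\to X'$ is a sequence of linear maps $u_k\colon X_k\to X'_k$, taken modulo sequences of rank $o(n_k)$. We put
\[
\dim X=\lim \frac{\dim_FX_k}{n_k},\qquad \rk u=\lim\frac{\Rank u_k}{n_k}.
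\]
Spaces form a $K$-linear abelian category. Kernels and cokernels are computed termwise from any representative, and every short exact sequence splits. Dimension is additive and vanishes only on the zero object. The functors $\Hom(U,-)$ are exact and together detect exactness, so we may argue with elements.

An \textbf{asymptotic $\Alg$-module} is a space $X$ with an $F$-algebra homomorphism $\Alg\to\End X$. This action extends to $\Alg_K$; actions of $K$-algebras are always taken $K$-linear. We call $X$ \textbf{genuine} if it is given by a sequence of $\Alg$-modules. We call it \textbf{bounded} if, in addition, the composition factors of these modules have bounded dimension. For a finitely presented right module $M$, the space $M\otimes_\Alg X$ is defined as a cokernel using a presentation of $M$, and is functorial in $M$.

\begin{definition}
The \textbf{error} of a morphism of spaces $u\colon Z\to X$ between asymptotic $\Alg$-modules is
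\[
\dim\ker u+\dim\coker u+\sum_i\rk(x_iu-ux_i).
\]
We call $X$ \textbf{approximable} if it receives morphisms of arbitrarily small error from bounded asymptotic modules.
\end{definition}

Errors are subadditive under direct sums and composition. Hence finite direct sums of approximable modules are approximable, and so is any module having approximable submodules of arbitrarily small codimension.

\begin{lemma}\label{lem:dictionary}
\begin{enumerate}
\item If $\Alg$ is rank-stable, then every asymptotic $\Alg$-module is isomorphic to a genuine one.
\item If every asymptotic $\Alg$-module is approximable, for every sequence $(n_k)$, then $\Alg$ is rank-stable. If moreover $\Alg$ has a one-dimensional module, then one can take $n'=n$ in Definition~\ref{def:stable}.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $X\neq0$, and represent the generators by matrices on $X_k$. The relations hold up to rank $o(n_k)$. By \cite[Lemma~3.2]{BBG}, for small $\delta$ the solution in Definition~\ref{def:stable} can be chosen with $|n'-n|=O(\eps n)$. Letting $\eps$ tend to zero slowly with $k$, we obtain $\Alg$-modules $Z_k$ for which the coordinate maps $Z_k\to X_k$ define an isomorphism.

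(2) Suppose the conclusion fails for some $\eps$. Then there are tuples of size $n_k$, on which the relations have normalized rank below $1/k$, that have no solution of the required kind within $\eps$. They are not solutions themselves, so $n_k>k$. They define an asymptotic module $X$ of dimension $1$. Take a bounded $Z$ and a morphism $u\colon Z\to X$ of error $\eta$. After changing $u_k$ in rank $O(\eta n_k)$, we can choose a basis of $Z_k$ in which $u_k$ is the coordinate inclusion or projection. The matrices of the $x_i$ on $Z_k$ then form a solution within rank $O(\eta n_k)$ of the given tuple, for most $k$. This is a contradiction when $\eta$ is small.

For the last assertion, first replace $Z_k$ by a submodule of dimension at most $n_k$ and within $O(1)$ of $\min\{n_k,\dim_F Z_k\}$. This is possible because $Z$ is bounded. Then add one-dimensional summands to reach dimension $n_k$. The error remains $O(\eta)$.
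\end{proof}

The next lemma is a uniform version of \cite[Theorem~5.1]{BBG}.

\begin{lemma}\label{lem:finite}
\begin{enumerate}
\item If $N$ is an $\Alg_K$-module with $\dim_KN<\infty$ and $U$ is a space, then $N\otimes_KU$ is bounded.
\item An asymptotic module annihilated by an ideal $I$ of finite codimension in $\Alg_K$ is isomorphic to a bounded one.
\end{enumerate}
\end{lemma}

\begin{proof}
Matrices over $K$ are represented by sequences of matrices over $F$, and any finitely many polynomial identities among them hold for most $k$. Thus $N$ is represented by $\Alg$-modules $N_k$ of dimension $\dim_KN$, which proves (1).

For (2), take $N=\Alg_K/I$. Right multiplication by $x_i$ on $N$ is represented, for most $k$, by an $\Alg$-endomorphism $R_{i,k}$ of $N_k$. Let $A_{i,k}$ represent $x_i$ on $X_k$. The module $X=N\otimes_{\Alg_K}X$ is the cokernel of the map $(N\otimes_KX)^d\to N\otimes_KX$ with components $R_{i,k}\otimes1-1\otimes A_{i,k}$. These are $\Alg$-endomorphisms of $N_k\otimes_FX_k$, where $\Alg$ acts on the first factor. So the termwise cokernels are $\Alg$-modules whose composition factors have dimension at most $\dim_KN$.
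\end{proof}

\begin{lemma}\label{lem:fitting}
Let $\Sigma\sub\Alg_K$ be a multiplicatively closed set of commuting elements. Assume that for every $s\in\Sigma$ and every $i$ there is $s'\in\Sigma$ with $s'x_i\in\Alg_Ks$ and $x_is'\in s\Alg_K$. Then every asymptotic module is a direct sum of submodules $X=X_\tor\oplus X_\inv$, where $\Sigma$ acts invertibly on $X_\inv$, and the subspaces $\ker s$ lie in $X_\tor$ and have arbitrarily small codimension in it.
\end{lemma}

\begin{proof}
Let $\kappa=\sup_s\dim\ker s$. The kernels form a directed family. Choose an increasing sequence $X^j$ of them with $\dim X^j\to\kappa$, represented by termwise nested subspaces. Let $j(k)$ be the largest $j\le k$ with $\dim_FX^j_k\le(\kappa+1/j)n_k$; it is defined for most $k$ and tends to infinity. Then $X_\tor=(X^{j(k)}_k)$ has dimension $\kappa$ and contains every $X^j$. It contains every $\ker s$, because $\dim(\ker s+X^j)\le\kappa$ for all $j$. Dually, there is a subspace $X_\inv$ of codimension $\kappa$ that lies in every $sX$, and it is the largest such subspace.

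We have $x_i\ker s\sub\ker s'$ and $x_is'X\sub sX$, so both subspaces are submodules. For $s,s_0\in\Sigma$,
\[
\dim(\ker s_0\cap sX)=\dim\ker(s_0s)-\dim\ker s\le\kappa-\dim\ker s .
\]
Varying $s$ gives $\ker s_0\cap X_\inv=0$. Hence $s_0$ is invertible on $X_\inv$, and varying $s_0$ gives $X_\tor\cap X_\inv=0$.
\end{proof}

\section{Tiling Lemmas}\label{sec:tiling}

The first lemma is a standard fact on locally linearly dependent operators \cite{BS,MS}, and the second is the tiling argument of \cite{Bachner2}. We include proofs in the form we need.

\begin{lemma}\label{lem:lld}
Let $w_1,\dots,w_m\colon V\to V'$ be linear maps of finite-dimensional $F$-vector spaces. If $w_1v,\dots,w_mv$ are linearly dependent for every $v$, then some non-trivial linear combination of the $w_j$ has rank less than $m$.
\end{lemma}

\begin{proof}
The kernels of the non-trivial combinations cover $V$. If $|F|=q$ is finite, there are fewer than $q^m$ of them, so one has codimension less than $m$. If $F$ is infinite, choose $v_0$ for which the span $V_0$ of the $w_jv_0$ has maximal dimension, and a non-trivial combination $w$ with $wv_0=0$. If $wv\notin V_0$ for some $v$, then $v_0+\lambda v$ gives a larger span for all but finitely many $\lambda$. Hence $wV\sub V_0$, and $\dim_F V_0<m$.
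\end{proof}

\begin{lemma}\label{lem:tiling}
Let $X$ be a space and let $w_1,\dots,w_m\in\End X$. Suppose that every non-trivial $K$-linear combination of the $w_j$ is invertible. Then there is a subspace $U\sub X$ such that $(w_1,\dots,w_m)\colon U^m\to X$ is an isomorphism.
\end{lemma}

\begin{proof}
Choose representatives $w_{j,k}$, and let $\mu_k$ be the largest nullity of a non-trivial $F$-linear combination of them. The maximizing coefficients define a non-zero element of $K^m$, so $\mu_k=o(n_k)$. Choose $U_k$ maximal such that $U_k^m\to X_k$ is injective, and let $R_k$ be the image. By maximality, the vectors $w_{j,k}v$ are dependent modulo $R_k$ for every $v$. By Lemma~\ref{lem:lld}, some non-trivial combination has rank less than $m$ modulo $R_k$. So $R_k$ has codimension at most $m+\mu_k=o(n_k)$.
\end{proof}

Now let $Q$ be a $K$-algebra with a nilpotent element $\pi$ such that $\pi Q=Q\pi$ and $\overline Q=Q/\pi Q$ is semisimple Artinian. Choose idempotents $e_i\in Q$ such that the $\overline Qe_i$ list the simple $\overline Q$-modules without repetition. Let $D_i$ be the division algebra $e_i\overline Qe_i$, and let $C_i\sub Qe_i$ lift a basis of the right $D_i$-space $\overline Qe_i$. For an asymptotic $Q$-module $X$ and $l\ge1$, put
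\[
M_l=\ker\pi^l\big/\big(\ker\pi^{l-1}+\pi\ker\pi^{l+1}\big).
\]
This is an asymptotic $\overline Q$-module. We say that $(l,i)$ \textbf{occurs} in $X$ if $e_iM_l\ne0$. Only finitely many pairs occur.

\begin{lemma}\label{lem:jordan}
For each pair $(l,i)$ occurring in $X$, let $W_{l,i}$ be a non-empty finite subset of $e_iQe_i$ that is $K$-linearly independent in $D_i$. Then there are non-zero subspaces $U_{l,i}\sub e_i\ker\pi^l$ such that the maps
\[
\pi^jcw\colon U_{l,i}\to X\qquad(0\le j<l,\ c\in C_i,\ w\in W_{l,i})
\]
together form an isomorphism from the direct sum of their domains onto $X$.
\end{lemma}

\begin{proof}
By semisimplicity, $M_l=\bigoplus_i\overline Qe_i\otimes_{D_i}e_iM_l=\bigoplus_i\bigoplus_{c\in C_i}c\,e_iM_l$. Apply Lemma~\ref{lem:tiling} to $W_{l,i}$ acting on $e_iM_l$. Lift the resulting subspace, along a splitting of $e_i\ker\pi^l\to e_iM_l$, to a subspace $U_{l,i}$. The sum $H_l=\bigoplus_{i,c,w}cwU_{l,i}\sub\ker\pi^l$ then maps isomorphically onto $M_l$.

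The rest is the construction of a Jordan basis. The map $\pi$ embeds $\ker\pi^{l+1}/\ker\pi^l$ in $\ker\pi^l/\ker\pi^{l-1}$, with cokernel $M_l$. By descending induction on $l$, the maps $\pi^{l'-l}$ give an isomorphism $\bigoplus_{l'\ge l}H_{l'}\to\ker\pi^l/\ker\pi^{l-1}$. Taking all $l$ together proves the lemma.
\end{proof}

If $U$ is a space and $X$ is an asymptotic $\Alg$-module, then $\Hom(U,X)$ is an ordinary $\Alg_K$-module.

\begin{lemma}\label{lem:tiles}
Let $X$ be an asymptotic $\Alg$-module. Suppose that for every $\eta>0$ there are finitely many spaces $U_\alpha$, finite-dimensional $\Alg_K$-modules $N_\alpha$ and $K$-linear maps $\theta_\alpha\colon N_\alpha\to\Hom(U_\alpha,X)$ such that:
\begin{enumerate}
\item the induced map $u\colon\bigoplus_\alpha N_\alpha\otimes_KU_\alpha\to X$ is an isomorphism of spaces;
\item each $x_i\theta_\alpha-\theta_\alpha x_i$ has rank at most $\eta\dim_KN_\alpha$ over $K$.
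\end{enumerate}
Then $X$ is approximable.
\end{lemma}

\begin{proof}
The domain of $u$ is bounded, by Lemma~\ref{lem:finite}. The map $x_iu-ux_i$ vanishes on $\bigoplus_\alpha\ker(x_i\theta_\alpha-\theta_\alpha x_i)\otimes_KU_\alpha$. So the error of $u$ is at most $d\eta\dim X$.
\end{proof}

\section{Stability}\label{sec:stability}

\subsection{Algebras finite over their centres}

\begin{theorem}\label{thm:PI}
Suppose that $\Alg$ is a finite module over a finitely generated central subalgebra $\Cen$. Assume that for every separable field extension $K/F$ and every non-maximal prime $\p$ of $\Cen_K=K\otimes_F\Cen$, the Jacobson radical of $(\Alg_K)_\p$ has the form $\pi(\Alg_K)_\p=(\Alg_K)_\p\pi$. Then every asymptotic $\Alg$-module is approximable. In particular, $\Alg$ is rank-stable.
\end{theorem}

\begin{proof}
Suppose otherwise. Let $I$ be maximal among the ideals of $\Cen_K$ that annihilate a non-approximable asymptotic module, and let $X$ be such a module. Take a minimal prime $\p$ over $I$, and apply Lemma~\ref{lem:fitting} with $\Sigma=\Cen_K\setminus\p$. For $s\in\Sigma$, the submodule $\ker s$ is annihilated by $I+(s)\supsetneq I$, so it is approximable. Hence $X_\tor$ is approximable, and we may assume $X=X_\inv$. Then $X$ is an asymptotic module over
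\[
Q=(\Alg_K/I\Alg_K)_\p,
\]
which is finite over the Artinian local ring $(\Cen_K/I)_\p$. If $\p$ is maximal, then $\dim_KQ<\infty$ and Lemma~\ref{lem:finite} gives a contradiction.

So let $\p$ be non-maximal. Choose $t_1,\dots,t_g\in\Cen_K$ lifting a transcendence basis of $\Cen_K/\p$. Then $E=K(t_1,\dots,t_g)$ is a central subfield of $Q$, and $\dim_EQ<\infty$. As $(\Alg_K)_\p$ is semilocal, its radical maps onto that of $Q$. Thus Lemma~\ref{lem:jordan} applies to $Q$, and we use its notation. Let $B_i\sub e_iQe_i$ lift an $E$-basis of $D_i$. A \emph{box} is the set of monomials in $t_1,\dots,t_g$ whose degree in each $t_j$ is below a given bound. We will take $W_{l,i}$ to consist of the products of the elements of $B_i$ with those of a box.

Fix a pair $(l,i)$ occurring in $X$, and let $P=Qe_i/\pi^lQe_i$. Since $Q\pi^l=\pi^lQ$, the action on $U_{l,i}$ defines an $\Alg_K$-linear map $P\to\Hom(U_{l,i},X)$. List the elements $\pi^jcb$, for $j<l$, $c\in C_i$ and $b\in B_i$, as $p_1,\dots,p_m$. They span $P$ over $E$. They are also independent over $E$: clearing denominators in a relation would contradict Lemma~\ref{lem:jordan} for a large box. In this basis the generators of $\Alg$ act by matrices over $K[t_1,\dots,t_g]$ divided by a common polynomial $q\ne0$.

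Choose non-constant $h_j\in K[t_j]$ such that $q,h_1,\dots,h_g$ have no common zero over $\overline K$. This can be done one variable at a time. Only finitely many $\alpha\in\overline K$ make $q(\alpha,t_2,\dots,t_g)$ identically zero, so take $h_1$ with no such root, and continue with the product of the $q(\alpha,t_2,\dots,t_g)$ over the roots of $h_1$. For every $L$, the polynomial $q$ is then a unit in
\[
R_L=K[t_1,\dots,t_g]/(h_1^L,\dots,h_g^L).
\]
So the same matrices make $N=R_L^m$ a finite-dimensional $\Alg_K$-module.

Use the box with bounds $L\deg h_j$, which is a basis of $R_L$. Let $\theta\colon N\to P$ send a tuple $(f_\nu)$ of polynomials supported in the box to $\sum f_\nu p_\nu$. Let $c_0$ bound the degrees of $q$ and of the numerators of our matrices. Suppose that each $f_\nu$ is $q$ times a polynomial supported in the smaller box with bounds $L\deg h_j-c_0$. Then every generator carries $(f_\nu)$ to a tuple of polynomials supported in the original box, so $\theta$ commutes with the generators on $(f_\nu)$. Such tuples form a subspace of $N$ of relative codimension $O(1/L)$.

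Do this for each pair occurring in $X$, and compose $\theta$ with $P\to\Hom(U_{l,i},X)$. Condition (1) of Lemma~\ref{lem:tiles} holds by Lemma~\ref{lem:jordan}, and condition (2) holds for large $L$. Hence $X$ is approximable, a contradiction.
\end{proof}

\begin{corollary}\label{cor:PI}
The hypothesis of Theorem~\ref{thm:PI} holds for the following algebras.
\begin{enumerate}
\item Finitely generated commutative normal domains of Krull dimension at most $2$.
\item The algebra $F\langle x,y\rangle/\langle xy-yx-y\rangle$, if $F$ has characteristic $p>0$.
\item The algebra $F[G]$, if $G$ has a normal subgroup $A\cong\Z^s$, with $s\le2$, whose index is finite and invertible in $F$.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) Take $\Cen=\Alg$. Normality and dimension are preserved by separable field extensions. So the localizations of $\Alg_K$ at non-maximal primes are fields or discrete valuation rings.

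(2) Take $\Cen=F[x^p-x,y^p]$. A non-maximal prime $\p$ meets $K[x^p-x]$ or $K[y^p]$ trivially. So $R=(\Alg_K)_\p$ is a central localization of one of the Ore extensions $K(x)[y;\sigma]$ and $K(y)[x;y\frac{d}{dy}]$, where $\sigma(x)=x-1$. It is therefore a domain whose left and right ideals are principal. In such a ring every non-zero ideal $aR=Rb$ also equals $bR$. Indeed, write $a=ub$, $b=av$ and $ua=au'$. Then $a=uav=au'v$, so $v$ is a unit.

(3) Take $\Cen=F[A]^G$. For non-maximal $\p$, the ring $R=K[A]_\p$ is a semilocal regular domain of dimension at most one, hence a principal ideal domain. Its radical $\pi R$ is $G$-invariant. So $\pi$ generates the same left and right ideal of the crossed product $(\Alg_K)_\p=R*(G/A)$. This ideal is nilpotent modulo $\p$, and the quotient by it is semisimple by Maschke's theorem for crossed products. Hence it is the radical.
\end{proof}

\subsection{The non-abelian Lie algebra of dimension two}

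\begin{theorem}\label{thm:aff}
Let $F$ have characteristic zero and let $\Alg=F\langle x,y\rangle/\langle xy-yx-y\rangle$. Then every asymptotic $\Alg$-module is approximable.
\end{theorem}

\begin{proof}
The monomials $y^jx^a$ form a basis of $\Alg_K$, and $yf(x)=f(x-1)y$ for $f\in K[x]$. It follows that Lemma~\ref{lem:fitting} applies both to the powers of $y$ and to $K[x]\setminus\{0\}$. For the latter and $s=f(x)$, take $s'=f(x-1)f(x)f(x+1)$. Put $\sigma(x)=x-1$ and
\[
N_{l,L}=\Alg_K/(\Alg_Ky^l+\Alg_Kx^L),
\]
a module with basis $y^jx^a$ ($j<l$, $a<L$). By Lemma~\ref{lem:fitting} for the powers of $y$, it suffices to treat two cases.

CASE I: $y^mX=0$ for some $m$. Decompose $X$ with respect to $K[x]\setminus\{0\}$. For $f\ne0$, the subspace $\sum_{j<m}y^j\ker f(x)$ is a submodule of $X_\tor$ containing $\ker f(x)$. It is annihilated by $y^m$ and by $\prod_{j<m}f(x-j)$, hence by an ideal of finite codimension. By Lemma~\ref{lem:finite}, $X_\tor$ is approximable.

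The summand $X_\inv$ is an asymptotic module over $Q=K(x)[y;\sigma]/(y^m)$. Apply Lemma~\ref{lem:jordan} with $\pi=y$, the single idempotent $1$, $C=\{1\}$ and $W=\{1,x,\dots,x^{L-1}\}$. This gives subspaces $U_l\sub\ker y^l$. Define $\theta_l\colon N_{l,L}\to\Hom(U_l,X_\inv)$ by sending each basis monomial to its action on $U_l$. Then $\theta_l$ commutes with $y$, and it commutes with $x$ on the monomials with $a<L-1$. So Lemma~\ref{lem:tiles} applies with $\eta=1/L$.

CASE II: $y$ is invertible on $X$. We claim that every non-zero element of $\Alg_K$ is invertible on $X$; this is an instance of the uniqueness of rank functions on simple Noetherian rings \cite{JL}. Let $f\in K[x]$ be irreducible. The subspaces $\ker f(x-j)=y^j\ker f(x)$, for $j\ge0$, have equal dimensions. They are independent, since the $f(x-j)$ are pairwise coprime. Hence they vanish, and $X$ is an asymptotic module over $R=K(x)[y^{\pm1};\sigma]$.

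The ring $R$ is a principal left and right ideal domain and is not Artinian. It is simple, because $\sigma$ has infinite order. If $z\in R$ is irreducible, then $R/Rz$ is a faithful simple module, so it has infinite dimension over its endomorphism ring. By the Jacobson density theorem, for every $m$ there are $r_1,\dots,r_m,s_1,\dots,s_m\in R$ with $s_ir_j\equiv\delta_{ij}\pmod{Rz}$. The map $(r_1,\dots,r_m)\colon(\ker z)^m\to X$ is therefore injective. As $m$ is arbitrary, $\ker z=0$. Every non-zero non-unit of $R$ is a product of irreducibles, so the claim follows.

Now apply Lemma~\ref{lem:tiling} to the $y^jx^a$ with $j,a<L$, obtaining $U\sub X$. Define $\theta\colon N_{L,L}\to\Hom(U,X)$ as in Case I. Both $x\theta-\theta x$ and $y\theta-\theta y$ have rank at most $L$, while $\dim_KN_{L,L}=L^2$. Lemma~\ref{lem:tiles} completes the proof.
\end{proof}

\section{Instability}\label{sec:instability}

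We call $\Alg$ \textbf{strongly unstable} if some asymptotic $\Alg$-module is not isomorphic to a direct summand of a genuine one. By Lemma~\ref{lem:dictionary}, such an algebra is not rank-stable. The stronger notion has the advantage of passing to finite extensions.

\begin{lemma}\label{lem:transfer}
Let $\Alg$ and $\mathcal B$ be finitely presented Noetherian algebras, with $\mathcal B$ strongly unstable. Then $\Alg$ is strongly unstable in each of the following cases:
\begin{enumerate}
\item $\mathcal B=\Alg/I$;
\item $\mathcal B$ is a subalgebra of $\Alg$ and a direct summand of it as a $\mathcal B$-bimodule, and $\Alg$ is a finitely generated right $\mathcal B$-module.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $X$ witness the strong instability of $\mathcal B$. In case (1), suppose that $X$ is a summand of a genuine $\Alg$-module $Z$. Then it is a summand of $\ann_Z(I)$. This is the common kernel of finitely many generators of the left ideal $I$, so it is computed termwise and is a genuine $\mathcal B$-module. In case (2), $X$ is a summand of $\Alg\otimes_{\mathcal B}X$ over $\mathcal B$. Hence the latter is not a summand of a genuine $\Alg$-module.
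\end{proof}

\subsection{An expander with an almost central operator}
Write $[k]=\{0,\dots,k-1\}$. We use the following theorem of Bourgain and Yehudayoff.

\begin{theorem}[\cite{BY}]\label{thm:BY}
There are constants $c>0$ and $d_0$ such that, for infinitely many $k$, there are $d_0$ strictly increasing partial maps $\psi_i$ from $[k]$ to $[k]$ with $|\bigcup_i\psi_i(T)|\ge(1+c)|T|$ for all $T\sub[k]$ of size at most $k/2$.
\end{theorem}

Adjoin the inverses of these maps. Applying the theorem to $T$ or to its complement, we get a family of $2d_0$ maps $\psi$ with
\begin{equation}\label{eq:expansion}
\sum_\psi|\psi(T)\setminus T|\ge c\min\{|T|,k-|T|\}\qquad\text{for all }T\sub[k].
\end{equation}
In the rest of this section $n_k=k^2$, and $\U$ contains the set of $k$ given by the theorem. Order $[k]\times[k]$ lexicographically, and consider the strictly increasing partial maps
\[
(\alpha,\beta)\mapsto(\psi(\alpha),\beta),\qquad(\alpha,\beta)\mapsto(\alpha,\beta+\alpha),\qquad(\alpha,\beta)\mapsto(\alpha,\beta-\alpha).
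\]
Let $V_k$ have basis $[k]\times[k]$. A partial map defines an operator on $V_k$ that kills the basis vectors outside its domain. We obtain operators $a_1,\dots,a_{2d_0+2}$ on the space $V=(V_k)$, which has dimension $1$.

Let $\tau$ be the operator defined by $(\alpha,\beta)\mapsto(\alpha,\beta+1)$. On $V_k$ it is nilpotent with $k$ Jordan blocks. So every non-zero polynomial in $\tau$ is invertible on $V$, and $V$ is an asymptotic module over the rational function field $E=F(\tau)$. The operators of the first kind commute with $\tau$ on $V_k$. On each Jordan block, the last two are powers of the shift or of its transpose, so their commutators with $\tau$ have rank at most $2k$. Thus all the $a_i$ are $E$-linear on $V$.

The following proof uses the leading-index argument of Dvir and Shpilka \cite{DS}.

\begin{lemma}\label{lem:simple}
Over any field, the only subspaces of $V$ invariant under all the $a_i$ are $0$ and $V$.
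\end{lemma}

\begin{proof}
Let $W=(W_k)$ be invariant. The leading index of a non-zero vector is the largest basis element in its support. Let $S\sub[k]\times[k]$ be the set of leading indices of vectors in $W_k$, so that $|S|=\dim_FW_k$. If $a$ is the operator of a strictly increasing partial map $\Psi$, then the leading indices of $W_k+aW_k$ include $S\cup\Psi(S)$. Hence $|\Psi(S)\setminus S|=o(k^2)$ for each of our maps.

Apply \eqref{eq:expansion} to the sets $S_\beta=\{\alpha:(\alpha,\beta)\in S\}$ and sum over $\beta$. This shows that $S$ differs in $o(k^2)$ elements from $S'=[k]\times T$, where $T=\{\beta:|S_\beta|>k/2\}$. So the last two maps move only $o(k^2)$ elements of $S'$ to its complement. On the other hand, each pair $\beta\in T$, $\beta'\in[k]\setminus T$ gives such a move, with $\alpha=|\beta-\beta'|$. Thus $|T|(k-|T|)=o(k^2)$, and $\dim W$ is $0$ or $1$.
\end{proof}

We encode the operators by subspaces in the usual way. Put $r=2d_0+5$ and $Y=V\oplus V$. Let $Y_1,\dots,Y_r\sub Y$ be the two summands, the diagonal, and the graphs of the $a_i$. All of these are $E$-submodules. We regard $Y$ as an asymptotic $F[t]$-module with $t$ acting as $\tau$.

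\begin{lemma}\label{lem:obstruction}
Let $T=(T_k)$ be a genuine $F[t]$-module, and let $T_i=(T_{i,k})$, for $1\le i\le r$, be given by $F[t]$-submodules of the $T_k$. Then there are no $F[t]$-linear morphisms $\iota\colon Y\to T$ and $p\colon T\to Y$ with $p\iota=1$ such that $\iota Y_i\sub T_i$ and $pT_i\sub Y_i$ for all $i$.
\end{lemma}

\begin{proof}
Suppose that they exist. Extension of scalars preserves ranks, so we may assume that $F$ is algebraically closed. Fix $k$, and let $\lambda_1,\dots,\lambda_m$ be the eigenvalues of $t$ on $T_k$, with multiplicity. Put
\[
f_j=(t-\lambda_1)\cdots(t-\lambda_j),\qquad\phi_j=p_kf_j\iota_k .
\]
Then $\phi_0$ has rank $2n_k-o(n_k)$, and $\phi_m=0$ by the Cayley--Hamilton theorem. Moreover,
\[
\phi_{j+1}=(\tau-\lambda_{j+1})\phi_j+(p_kt-\tau p_k)f_j\iota_k .
\]
The eigenspaces of $\tau$ on $V_k\oplus V_k$ have dimension at most $2k$. So the rank drops at each step by at most $2k+\Rank(p_kt-\tau p_k)$, which is $o(n_k)$ and does not depend on $j$. For each $k$ take the first $\phi_j$ of rank at most $n_k$. These maps define an endomorphism $\phi$ of $Y$ with $\rk\phi=1$.

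Every polynomial in $t$ preserves $T_{i,k}$, whatever its degree. Therefore $\phi$ preserves each $Y_i$. This forces $\phi=\phi'\oplus\phi'$, where $\phi'$ commutes with all the $a_i$. Then $\phi'V$ is an invariant subspace of dimension $1/2$, contradicting Lemma~\ref{lem:simple}.
\end{proof}

\subsection{An instability criterion}

\begin{theorem}\label{thm:criterion}
Let $\Alg$ be finitely presented and Noetherian. Suppose that there are an element $t\in\Alg$, ideals $J_1,\dots,J_r$ contained in an ideal $\m$, elements $u_i\in J_i$, and an $\Alg$-$E$-bimodule $B$ of finite dimension over $E$, such that:
\begin{enumerate}
\item $B/\m B$ is one-dimensional over $E$, and $t$ acts on it as $\tau$;
\item for each $i$, if $b\in B$ and $u_ib\in\sum_{j\ne i}J_jB$, then $b\in\m B$.
\end{enumerate}
Then $\Alg$ is strongly unstable.
\end{theorem}

\begin{proof}
For an asymptotic $\Alg$-module $Z$, let $T(Z)=Z/\m Z$, and let $T_i(Z)$ be the image of $\ann_Z(J_i)$ in $T(Z)$. These are additive functors, defined by finitely many generators of the ideals. If $Z$ is genuine they are computed termwise, so $T(Z)$ and the $T_i(Z)$ are of the form considered in Lemma~\ref{lem:obstruction}. By that lemma, it suffices to find an asymptotic module $X$ and an $F[t]$-isomorphism $T(X)\cong Y$ carrying $T_i(X)$ to $Y_i$. Take
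\[
X=(B\otimes_EY)\Big/\sum_jJ_jB\otimes_EY_j .
\]
Since $J_j\sub\m$, condition (1) gives $T(X)=(B/\m B)\otimes_EY\cong Y$, with $t$ acting as $\tau$. The image of $B\otimes_EY_i$ in $X$ is annihilated by $J_i$, so $Y_i\sub T_i(X)$.

Conversely, suppose that the image in $X$ of $\xi\in B\otimes_EY$ is annihilated by $J_i$. Let $\bar\xi$ be its image in $B\otimes_E(Y/Y_i)$. Then $u_i\bar\xi$ lies in $\big(\sum_{j\ne i}J_jB\big)\otimes_E(Y/Y_i)$. By (2) and the exactness of $\otimes_E$, we get $\bar\xi\in\m B\otimes_E(Y/Y_i)$. This says that the image of $\xi$ in $Y$ lies in $Y_i$.
\end{proof}

\begin{corollary}\label{cor:models}
The following algebras are strongly unstable.
\begin{enumerate}
\item $F[t,y,z]$, over any field.
\item $U(\n\rtimes\mathfrak c)$ in characteristic zero, where $\n$ and $\mathfrak c$ are finite-dimensional abelian Lie algebras with $\dim\n\ge2$ and $\dim\mathfrak c\ge1$.
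\item $F[A\rtimes C]$ in characteristic zero, where $A\cong\Z^s$ and $C\cong\Z^b$ with $s\ge2$ and $b\ge1$.
\end{enumerate}
\end{corollary}

\begin{proof}
In case (1) put $\n=Fy+Fz$ and $\mathfrak c=Ft$, with the trivial action. In case (3) put $\n=F\otimes_\Z A$. Let $S=\Sym(\n)$, and let $S_+$ be the ideal generated by $\n$. There is a non-zero homogeneous $f\in S$, of some degree $e\ge1$, that spans a line invariant under $\mathfrak c$ (or $C$). In case (1) take $f=y$. In the other cases take the product of the Galois conjugates of a common eigenvector in $\overline F\otimes_F\n$. The ideals
\[
I_i=f^{\,r-i}S_+^{(e+1)i}\qquad(1\le i\le r)
\]
are invariant, and $I_i$ is generated in degree $er+i$. As $\dim\n\ge2$, there is a form $g_i$ of degree $(e+1)i$ not divisible by $f$. Put $v_i=f^{r-i}g_i\in I_i$. In degree $er+i$, the ideals $I_j$ with $j>i$ vanish, and those with $j<i$ consist of multiples of $f^{r-i+1}$. Hence
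\begin{equation}\label{eq:independent}
v_i\notin\sum_{j\ne i}I_j .
\end{equation}

Put $\ell=er+r+1$, $\overline S=S/S_+^\ell$ and $B=\overline S\otimes_FE$. In cases (1) and (2), choose a linear form $\chi$ on $\mathfrak c$ and $t\in\mathfrak c$ with $\chi(t)=1$. Let $\n$ act on $B$ by multiplication, and let $h\in\mathfrak c$ act as $\ad h\otimes1+1\otimes\chi(h)\tau$. In case (3), choose $\chi\colon C\to\Z$ and $t\in C$ with $\chi(t)=1$. Let $a\in A$ act as multiplication by $\exp(a)\in\overline S$, and let $h\in C$ act as $h\otimes\tau^{\chi(h)}$.

In each case the subalgebra $U(\n)$, or $F[A]$, maps equivariantly onto $\overline S$. The preimages of $S_+$ and of the $I_i$ are invariant. So the right ideals $\m$ and $J_i$ of $\Alg$ that they generate are two-sided, with $\m B=S_+B$ and $J_iB=I_iB$. Let $u_i$ be a preimage of $v_i$. Condition (1) of Theorem~\ref{thm:criterion} is clear. If $b\notin S_+B$, then the component of $u_ib$ in degree $er+i<\ell$ is a non-zero $E$-multiple of $v_i$. As the $I_j$ are homogeneous, condition (2) follows from \eqref{eq:independent}.
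\end{proof}

\section{Lie Algebras, Commutative Algebras and Groups}\label{sec:classification}

\begin{theorem}\label{thm:Lie}
A finite-dimensional Lie algebra $\g$ over any field is rank-stable if and only if $\dim\g\le2$.
\end{theorem}

\begin{proof}
If $\dim\g\le2$, then $\g$ is abelian or has a basis with $[x,y]=y$. So it is rank-stable by Corollary~\ref{cor:PI}, Theorem~\ref{thm:aff} and Lemma~\ref{lem:dictionary}. Assume from now on that $\dim\g\ge3$.

CASE I: $F$ has positive characteristic. Then $U(\g)$ contains a central polynomial subalgebra in $\dim\g$ variables, over which it is free with a finite basis containing $1$ \cite[Chapter~VI, \S3]{Jacobson}. That subalgebra maps onto $F[t,y,z]$. Now apply Corollary~\ref{cor:models}(1) and both parts of Lemma~\ref{lem:transfer}.

CASE II: $F$ has characteristic zero and $\g$ is not solvable. We use \cite[Theorem~8.2]{BBG}: a finitely presented algebra is not rank-stable if it has a non-zero proper ideal, finitely generated as a left ideal, whose quotient is amenable and has no non-zero finite-dimensional module. Let $\mathfrak s\ne0$ be a semisimple quotient of $\g$, with Casimir element $\Omega$. The eigenvalues of $\Omega$ on finite-dimensional modules are non-negative rational numbers. So the non-zero algebra $U(\mathfrak s)/(\Omega+1)$ has no non-zero finite-dimensional module. It has polynomial growth and is therefore amenable. Since $U(\g)$ is Noetherian, the cited theorem applies.

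CASE III: $F$ has characteristic zero and $\g$ is solvable. By Lemma~\ref{lem:transfer}, it suffices to find a quotient of $\g$ as in Corollary~\ref{cor:models}(2). The ideal $\n=[\g,\g]$ is nilpotent, of codimension $b\ge1$. If $b\ge3$, then $\g/\n$ is such a quotient. Otherwise $\n\ne0$, and we pass to $\g/[\n,\n]$. This still has dimension at least $3$, since a nilpotent Lie algebra with one-dimensional abelianization is one-dimensional. So assume that $\n$ is abelian. If $b=1$, then $\g=\n\rtimes F$ with $\dim\n\ge2$, as required.

If $b=2$, pass to a further quotient in which $\n$ is an irreducible $\g$-module. If $\dim\n=1$, its centralizer has dimension at least $2$. It therefore contains a two-dimensional abelian subalgebra containing $\n$. This subalgebra is an ideal, so $\g\cong F^2\rtimes F$. If $\dim\n\ge2$, some $h\in\g$ acts on $\n$ by a non-zero operator. This operator is invertible by Schur's lemma, because $\g/\n$ is abelian. Then $\mathfrak c=\ker\ad h$ is a subalgebra complementary to $\n$, and $\g=\n\rtimes\mathfrak c$.
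\end{proof}

\begin{theorem}\label{thm:comm}
Let $R$ be a finitely generated commutative algebra over any field. If its Krull dimension is at least $3$, then $R$ is not rank-stable. If $R$ is a normal domain of Krull dimension at most $2$, then $R$ is rank-stable.
\end{theorem}

\begin{proof}
The second assertion is Corollary~\ref{cor:PI}(1). For the first, Noether normalization makes $R$ a finite module over a polynomial subalgebra in at least three variables. By Hochster's theorem \cite{Hochster}, a regular ring containing a field is a direct summand of each of its module-finite extension rings. Now apply Corollary~\ref{cor:models}(1) and Lemma~\ref{lem:transfer}.
\end{proof}

\begin{corollary}\label{cor:matrices}
Let $F$ be any field.
\begin{enumerate}
\item For every $\eps>0$ there is $\delta>0$ such that, for all $n$ and all $A,B\in\M_n(F)$ with $\rk(AB-BA)<\delta$, there are commuting $A',B'\in\M_n(F)$ with $\rk(A-A')<\eps$ and $\rk(B-B')<\eps$.
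\item The corresponding statement for three or more matrices is false, even if the size of the matrices is allowed to change.
\item The group $\Z^d$ is rank-stable over $F$ if and only if $d\le2$.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (1) follows from Corollary~\ref{cor:PI}(1) for $F[x,y]$ and the last assertion of Lemma~\ref{lem:dictionary}. Parts (2) and (3) are Theorem~\ref{thm:comm} for polynomial and Laurent polynomial rings.
\end{proof}

Over $\mathbb C$, adding scalars makes the matrices in (2) invertible. This changes neither their commutators nor their distance from the commuting tuples of the same size, so we obtain the counterexample requested in \cite[Remark~2]{EG}. The decompositions $\Z^3=\Z^2\times\Z$ and $F[t,y,z]=F[t]\otimes_FF[y,z]$ give the examples requested in \cite[Section~7]{BBG}.

\begin{theorem}\label{thm:poly}
A virtually polycyclic group $G$ is rank-stable over a field of characteristic zero if and only if its Hirsch length is at most $2$.
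\end{theorem}

\begin{proof}
If the Hirsch length is $s\le2$, then $G$ is virtually $\Z^s$ and Corollary~\ref{cor:PI}(3) applies. Suppose that it is at least $3$. Group algebras of virtually polycyclic groups are finitely presented and Noetherian. So Lemma~\ref{lem:transfer} allows us to replace $G$ by finite-index subgroups and by quotients until we reach a group as in Corollary~\ref{cor:models}(3).

Polycyclic groups are virtually torsion-free and, by Mal'cev's theorem, virtually nilpotent-by-abelian \cite{Segal}. We may thus assume that $G$ has a torsion-free nilpotent normal subgroup $N$ with $G/N\cong\Z^b$. We may also assume $b\ge1$: if $G=N$, replace $N$ by the kernel of a surjection onto $\Z$. If $b\ge3$ we are done. Otherwise $N\ne1$, and we pass to the quotient of $G$ in which $N$ becomes its torsion-free abelianization $A\cong\Z^s$. If $s=1$ then $N=A$, so in any case $s+b\ge3$. If $b=1$, then $G=A\rtimes\Z$ with $s\ge2$, as required.

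If $b=2$, pass to a further quotient in which $\mathbb Q\otimes A$ is irreducible. If now $A\cong\Z$, then after passing to a subgroup of index at most $2$ it is central. The preimage of $\Z\times0\sub G/A$ is then free abelian, so $G\cong\Z^2\rtimes\Z$. If $A$ has rank at least $2$, some $h\in G$ acts on it non-trivially. By Schur's lemma, $h-1$ is invertible on $\mathbb Q\otimes A$. Hence the centralizer $C$ of $h$ meets $A$ trivially, and the coset $hA$ splits into finitely many $A$-conjugacy classes. The group $G$ permutes these classes, and $AC$ is the stabilizer of the class of $h$. So $AC=A\rtimes C$ has finite index in $G$, and $C\cong\Z^2$.
\end{proof}

We end with two matters that these results leave open.

\begin{remark}
Normality cannot simply be dropped from Theorem~\ref{thm:comm}. The bimodule used for Corollary~\ref{cor:models}(1) is annihilated by $(y,z)^\ell$. So Theorem~\ref{thm:criterion} also applies to the one-dimensional algebra $F[t,y,z]/(y,z)^\ell$ and to the two-dimensional domain $F[t,y,z]/(y^\ell-z^{\ell+1})$. We do not classify the rank-stable commutative algebras that are not normal.
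\end{remark}

\begin{remark}
The proof of Corollary~\ref{cor:matrices}(1) gives no explicit value of $\delta$. One cannot do better than $\delta=O(\eps^2)$. To see this, let $A$ and $B$ be the two coordinate shifts on the basis $[2m]\times[2m]$, except that $B$ kills $(\alpha,m-1)$ for $\alpha\ge m$. Then $AB-BA$ has rank one, while $A^mB^m-B^mA^m$ has rank $m^2$. If a commuting pair lies within rank $\rho$ of $(A,B)$, then $m^2\le4m\rho$. So $\rho\ge\sqrt n/8$, where $n=4m^2$. We do not know whether $\delta$ can be taken polynomial in $\eps$.
\end{remark}

\end{document}
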